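\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\cactus}[2]{\mathfrak{K}_{#1}(#2)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\br}{br}

\title{Secant varieties beyond the cactus barrier,\\
nonlinear catalecticant matrices\\
and explicit forms of nearly maximal border rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

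\begin{document}
\maketitle

\begin{abstract}
The rank of a matrix of linear forms cannot certify a border rank larger than the generic cactus rank.
We break this barrier by an unbounded factor on Segre--Veronese varieties that have a factor $\PP^1$ of high degree.
For instance, for each $n$ and all large $d$ we write down a sum of monomials of bidegree $(3,d)$ on $\PP^n\times\PP^1$
whose border rank is at least $n^2d/900$.
This is the largest possible value up to an absolute constant, while the barrier is at most $(2n+2)(d+1)$.
We also obtain determinantal equations for all the secant varieties in this range.
They are minors of a nonlinear analogue of the catalecticant matrix,
which for fixed $n$ has size $O(d)$ and entries of bounded degree.
The results extend to $Y\times\PP^1$ for any projective variety $Y$.
They rest on the construction of a graded Artin algebra in which the points of $Y$ have small order of nilpotency,
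while the exponential of a general vector moves the part of low degree off itself.
\end{abstract}

\medskip
{\footnotesize
\noindent\textbf{keywords:}
secant variety, cactus barrier, border rank, explicit tensors, catalecticant minors,
Segre--Veronese variety, Artin algebra.\par}

\section{Introduction}\label{sec_intro}

The base field is $\CC$.
Two central problems about secant varieties are to find their equations, and to find explicit points lying outside them.
The classical tool for both is a matrix of linear forms, such as a catalecticant or a Young flattening \cite{IK99,LO13}.
Buczy\'nska and Buczy\'nski \cite{BB14} discovered that, for Veronese embeddings of high degree,
the catalecticant minors cut out the cactus variety, which is usually larger than the secant variety.
The same obstruction affects every matrix of linear forms \cite{Gal17,EGOW18,GMOW19,Buc26},
and cactus varieties fill the ambient space long before secant varieties do \cite{BR13}.
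This limitation is known as the \emph{cactus barrier}.

We treat both problems for products $Y\times\PP^1$ in which the second factor is embedded in high degree.
When $Y$ is a cubic Veronese variety or a balanced Segre product of three factors,
we solve them up to an absolute constant factor in the rank.

\subsection{Explicit forms beyond the cactus barrier}

We begin with the simplest case of the main result. The terminology is recalled after the statement.

\begin{thm}\label{thm_cubics}
Let $n\ge1$, put $m=\binom{n+3}{3}$, and let $\mu_0,\dots,\mu_{m-1}$ be the cubic monomials in $x_0,\dots,x_n$.
For $d\ge m^{5m}$ consider the form of bidegree $(3,d)$
\[
  F=\sum_{i=0}^{m-1}\mu_i\,u^{d-a_i}v^{a_i},\qquad a_i=\lfloor d/2\rfloor+m^{5i}.
\]
With respect to the Segre--Veronese variety $\PP^n\times\PP^1\subset\PP(S^3\CC^{n+1}\otimes S^d\CC^2)$,
the border rank of $F$ satisfies
\[
  \br(F)\ \ge\ \frac{n^2d}{900}.
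\]
Every form of this bidegree has border rank at most $\binom{n+2}{2}(d+1)$ and cactus rank at most $(2n+2)(d+1)$.
\end{thm}

Let $X$ be a projective variety spanning its ambient space.
The \emph{secant variety} $\sigma_r(X)$ is the closure of the set of points that lie in the span of $r$ points of $X$.
The \emph{border rank} $\br(F)$ is the least $r$ with $[F]\in\sigma_r(X)$.
The \emph{cactus rank} of $F$ is the least length of a finite subscheme of $X$ whose span contains $[F]$.
The \emph{cactus variety} $\cactus{r}{X}$ is the closure of the set of points of cactus rank at most $r$.

The barrier is the following statement \cite[Thm~1.3]{Buc26}.
If $X$ is smooth and a matrix of linear forms has rank at most $c$ on $X$,
then it has rank at most $cr$ on $\cactus{r}{X}$.
Thus, in the setting of Theorem~\ref{thm_cubics}, comparing the ranks of such a matrix at a point and on $X$
never proves a bound better than $(2n+2)(d+1)$, whatever the size of the matrix.
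Our bound is larger by a factor of order $n$.

A few earlier results go past the barrier.
Ga{\l}\k{a}zka, Ma\'ndziuk and Rupniewski \cite{GMR23} distinguish $\sigma_{14}$ from $\mathfrak{K}_{14}$ for Veronese varieties.
Dole\v{z}\'alek and Micha{\l}ek \cite{DM26} use matrices with quadratic entries
to separate $\sigma_n$ from $\mathfrak{K}_n$ for $n\times n\times n$ tensors, $n\ge14$.
In that format Landsberg and Micha{\l}ek \cite{LM19} constructed explicit tensors of border rank at least $2.02n$.
Lovitz \cite{Lov26} recently reached $3n-o(n)$, and showed that matrices of linear forms stop at $2n-1$.
In the last two papers \emph{explicit} means that the coordinates are integers which can be written down
in time polynomial in the dimension of the ambient space. We use the word in the same sense.
To our knowledge, no explicit points of any Segre--Veronese varieties were known to exceed the barrier by an unbounded factor.
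Our method needs the factor $\PP^1$, and it does not improve the bounds for $n\times n\times n$ tensors;
see Section~\ref{sec_improving}.

\subsection{An arbitrary first factor}

From now on $W$ is a vector space of dimension $m\ge3$,
and $Y\subset\PP W$ is a projective variety not contained in a hyperplane,
with affine cone $\hat Y$ and Hilbert function $H_Y$.
Let $U$ be a vector space with basis $u,v$, and put
\[
  X_d:=\bigl\{[y\otimes\ell^d]\ \big|\ [y]\in Y,\ [\ell]\in\PP U\bigr\}\subset\PP(W\otimes S^dU).
\]
Border ranks in $W\otimes S^dU$ refer to $X_d$. We allow $d=0$, in which case $X_0=Y$.
Apart from $m$, the estimates involve $Y$ only through the number
\[
  \lambda=\lambda(Y):=\min\{j\ge1\mid H_Y(j)\le2^j\}.
\]
Note that $\lambda\ge2$.
For Veronese varieties of a fixed degree, and for $\PP^n\times\PP^n\times\PP^n$, we have $\lambda=O(\dim Y)$;
see Lemma~\ref{lem_lambda}.

\begin{thm}\label{thm_explicit}
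Let $w_0,\dots,w_{m-1}$ be any basis of $W$, let $d\ge m^{5m}$, and put $a_i=\lfloor d/2\rfloor+m^{5i}$.
Then
\[
  F=\sum_{i=0}^{m-1}w_i\otimes u^{d-a_i}v^{a_i}
  \qquad\text{satisfies}\qquad
  \br(F)\ge\frac{md}{25\lambda}.
\]
\end{thm}

For comparison, the expected border rank of a general point is $\lceil m(d+1)/(\dim Y+2)\rceil$.
Letting $Y$ grow with $d$, we can express the gain over the barrier in terms of the ambient dimension.

\begin{cor}\label{cor_gap}
Let $\varepsilon>0$. For infinitely many $N$ there is a two-factor Segre--Veronese variety $X\subset\PP^{N-1}$
and an explicit form with coefficients $0$ and $1$, whose border rank is at least
$(\log N)^{1/2-\varepsilon}$ times the largest cactus rank of a point of $\PP^{N-1}$.
\end{cor}

\subsection{Secant variety versus nonlinear catalecticant minors}

These lower bounds are certified by determinantal equations.

\begin{thm}\label{thm_equations}
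For all $d,r\ge1$ there is a matrix $M_r(F)$, whose entries are polynomials in $F\in W\otimes S^dU$,
with the following properties.
\begin{enumerate}
\item\label{item_vanish}
  The columns of $M_r(F)$ are dependent whenever $[F]\in\sigma_r(X_d)$.
\item\label{item_nontrivial}
  If $r<md/(25\lambda)$, then the columns are independent for general $F$.
  If also $d\ge m^{5m}$, then they are independent for the form in Theorem~\ref{thm_explicit}.
\item\label{item_size}
  The matrix has $O(d)$ rows and $O(r)$ columns, and its entries have degree $O(1)$,
  with constants depending only on $Y$.
  If $Y$ is defined over $\QQ$, then so is the matrix.
\end{enumerate}
\end{thm}

Thus the maximal minors are nontrivial equations of $\sigma_r(X_d)$ in the range given in \ref{item_nontrivial}.
The matrix is defined in \eqref{equ_matrix}.
It is assembled from Toeplitz blocks, and for fixed $Y$ it can be written down and tested
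with a number of arithmetic operations polynomial in $d$ and $r$.
The same construction applied to a single point $Y$ gives the catalecticant matrix of a binary form.

\subsection{Products with a binary form}

Border rank is not multiplicative under tensor products \cite{CGJ19}.
Lower bounds from matrices of linear forms do multiply \cite{CJZ18}, but they are subject to the barrier.
We obtain a product theorem that is not.

\begin{thm}\label{thm_product}
There is a nonzero form $R$ on $W$ of degree less than $m^5$ such that
\[
  \br(G\otimes f)\ \ge\ \frac{m}{20\lambda}\,\br(f)
\]
for every $G\in W$ with $R(G)\ne0$ and every nonzero binary form $f$ of any degree.
\end{thm}

For example, for a general cubic $G$ in any number of variables and for all $f$, the estimates of Section~\ref{sec_proofs} give
\[
  \tfrac{1}{2160}\br(G)\br(f)\ \le\ \br(G\otimes f)\ \le\ \br(G)\br(f).
\]

\subsection{The underlying Artin algebra}

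Let $A=\bigoplus_jA_j$ be a nonzero finite-dimensional graded quotient of $\Sym W$.
We write $A_{<k}=\bigoplus_{j<k}A_j$, and we denote by $a_j$ the component of degree $j$ of $a\in A$.
Each $G\in W$ defines an invertible element $\exp(G)=\sum_jG^j/j!$ of $A$.
We call $G$ \emph{$k$-separating} if
\[
  A_{<k}\ \cap\ \exp(G)\,A_{<k}=0 .
\]
All the results above come from the following one.

\begin{thm}\label{thm_algebra}
Put $t=\lfloor m/3\rfloor$.
There are an algebra $A$ as above, positive integers $\alpha$ and $k$ with $k/\alpha=t/(2\lambda)$,
and a nonzero form $R$ on $W$ of degree less than $m^5$, such that
\begin{enumerate}
\item\label{item_nilpotent} $y^{\alpha+1}=0$ in $A$ for every $y\in\hat Y$;
\item\label{item_separating} every $G\in W$ with $R(G)\ne0$ is $k$-separating.
\end{enumerate}
\end{thm}

Several ingredients are borrowed.
The matrix $M_r(F)$ expresses Pad\'e approximation with multiplicities,
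and it is modelled on the list decoding algorithm of Guruswami and Sudan \cite{GS99}.
Forms of low degree along the directions in $\hat Y$ are familiar from the theory of prolongations \cite{LM04}.
Producing equations by counting coefficients is standard; see \cite{KV20} for the case of tensors.
So is the use of a lacunary monomial curve to avoid hypersurfaces of bounded degree; compare \cite{Raz10}.
Applied to $Y$ alone, these last two ideas give a lower bound independent of $d$.
The new point is the factor $d$, and it is property~\ref{item_separating} that provides it.

\subsection*{Overview}

Section~\ref{sec_matrices} attaches a matrix to an Artin algebra and gives a criterion for its injectivity.
The next three sections prove Theorem~\ref{thm_algebra}.
In Section~\ref{sec_cones} we construct auxiliary hypersurfaces and the form $R$.
In Section~\ref{sec_limits} we prove a set-theoretic version of the separating property,
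and in Section~\ref{sec_powers} we turn it into the linear one.
Section~\ref{sec_proofs} contains the proofs of the other results stated above.
Section~\ref{sec_improving} discusses which of the hypotheses are necessary.

\section{Nonlinear catalecticant matrices}\label{sec_matrices}

In this section $A$ is a nonzero finite-dimensional graded quotient of $\Sym W$,
and $\alpha$ is a positive integer such that $y^{\alpha+1}=0$ in $A$ for all $y\in\hat Y$.
We record $F\in W\otimes S^dU$ by a polynomial $\Phi_F\in W[s]$, as follows:
\[
  F=\sum_{a=0}^d\binom da F_a\otimes u^{d-a}v^a,
  \qquad
  \Phi_F(s):=\sum_{a=0}^dF_a\,s^{a+1}.
\]
If $F=y\otimes(u+\tau v)^d$, then $F_a=\tau^ay$, and therefore
\begin{equation}\label{equ_simple_pole}
  \Phi_F\equiv\frac{ys}{1-\tau s}\pmod{s^{d+2}}.
\end{equation}
The \emph{nonlinear catalecticant} of $F$ is the linear map
\begin{equation}\label{equ_matrix}
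\begin{aligned}
  M_r(F)\colon\ A\otimes\CC[s]_{\le\alpha r}&\longrightarrow\bigoplus_{j\ge1}A_j\otimes\CC[s]/(s^{j(d+2)}),\\
  \psi&\longmapsto\Bigl(\bigl(\exp(-\Phi_F)\,\psi\bigr)_j\bmod s^{j(d+2)}\Bigr)_{j\ge1}.
\end{aligned}
\end{equation}
Here the subscript $j$ refers to the grading of $A$.
We write the map as a matrix using the powers of $s$ and a homogeneous basis of $A$.
It has $(\alpha r+1)\dim A$ columns and $(d+2)\sum_jj\dim A_j$ rows.
For $i\le j$, the block from $A_i$ to $A_j$ is multiplication by $(-\Phi_F)^{j-i}/(j-i)!$,
so its entries are forms of degree $j-i$ in $F$. The other blocks are zero.
In particular, every minor is homogeneous in $F$.

\begin{example}
The definition also makes sense when $W=\CC y$, $A=\CC[y]/(y^2)$ and $\alpha=1$, so that $F$ is a binary form.
Then $M_r(F)$ sends $q+py$ to $p-q\Phi_F$ modulo $s^{d+2}$.
Eliminating $p$ identifies its kernel with the kernel of the usual
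$(d-r+1)\times(r+1)$ catalecticant matrix $(F_{a+i})$.
\end{example}

\begin{prop}\label{prop_secant_in_locus}
If $[F]\in\sigma_r(X_d)$, then $M_r(F)$ is not injective.
\end{prop}

\begin{proof}
Failure of injectivity is a closed condition on $F$.
So we may assume that $F=\sum_{i=1}^ry_i\otimes(u+\tau_iv)^d$ with $y_i\in\hat Y$.
Put $\Phi=\sum_iy_is/(1-\tau_is)\in W[[s]]$. Since $y_i^{\alpha+1}=0$, we have
\[
  \psi:=\exp(\Phi)\prod_{i=1}^r(1-\tau_is)^\alpha
   =\prod_{i=1}^r\ \sum_{j=0}^{\alpha}\frac{y_i^{\,j}}{j!}\,s^j(1-\tau_is)^{\alpha-j}.
\]
This is a polynomial in $s$ of degree at most $\alpha r$, and $\psi(0)=1$.
By \eqref{equ_simple_pole}, the difference $\Phi-\Phi_F$ is divisible by $s^{d+2}$.
Hence
\[
  \bigl(\exp(-\Phi_F)\psi\bigr)_j=\frac{(\Phi-\Phi_F)^j}{j!}\prod_{i=1}^r(1-\tau_is)^\alpha
\]
is divisible by $s^{j(d+2)}$, and $\psi$ lies in the kernel.
\end{proof}

In the opposite direction we have the following criterion.

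\begin{prop}\label{prop_injective}
Let $h,k\ge1$. Suppose that $F\in W\otimes S^dU$ is nonzero and divisible by $(uv)^{h-1}$,
and that $\Phi_F(s_0)$ is $k$-separating for infinitely many $s_0\in\CC$.
Then $M_r(F)$ is injective whenever $\alpha r<kh$. Consequently $\br(F)\ge kh/\alpha$.
\end{prop}

\begin{proof}
The divisibility assumption says that $s^h$ divides $\Phi_F$ and that $\deg\Phi_F\le d+2-h$.
Take $\psi\in\ker M_r(F)$ and put $\chi=\exp(-\Phi_F)\psi\in A[s]$.
Thus $s^{j(d+2)}$ divides $\chi_j$ for every $j$.

Let $j\ge k$, so that $\alpha r<jh$. Then
\[
  \deg\chi_j\le\alpha r+j(d+2-h)<j(d+2),
\]
and so $\chi_j=0$.
Moreover, $\psi_j=\sum_{i\le j}\Phi_F^{\,j-i}\chi_i/(j-i)!$ is divisible by $s^{jh}$, because $h\le d+2$.
Its degree is at most $\alpha r<jh$, so $\psi_j=0$ too.

It follows that for every $s_0\in\CC$ the element $\psi(s_0)=\exp(\Phi_F(s_0))\chi(s_0)$
lies in $A_{<k}\cap\exp(\Phi_F(s_0))A_{<k}$.
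Therefore $\psi$ vanishes at infinitely many points, and $\psi=0$.
The bound on the border rank follows from Proposition~\ref{prop_secant_in_locus}.
\end{proof}

\section{Cones with a general vertex}\label{sec_cones}

We start the proof of Theorem~\ref{thm_algebra}. For the rest of the paper we put
\[
  t=\lfloor m/3\rfloor,\qquad p=m-t .
\]
The algebra $\Sym W$ acts on polynomial functions on $W$ by differentiation, and we denote this action by $\hook$.
Thus $y^\lambda\hook P=0$ means that $P$ has degree less than $\lambda$ on every line with direction $y$.

We first find forms of degree $t$ with this property for all $y\in\hat Y$.
There is enough room to require also that they define cones with a general vertex.
The freedom to move the vertex will be essential in Section~\ref{sec_limits}.

\begin{lemma}\label{lem_cones}
There is a nonzero polynomial $P(z_1,\dots,z_{p-1};x)$ on $W^{p-1}\times W$, homogeneous of degree $t$ in $x$,
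such that for all $z_1,\dots,z_{p-1}\in W$ the form $P(z_1,\dots,z_{p-1};\cdot)$ is annihilated
by each $z_i$, and by $y^\lambda$ for each $y\in\hat Y$.
\end{lemma}

\begin{proof}
Let $K$ be the function field of $W^{p-1}$, and regard $z_1,\dots,z_{p-1}$ as independent vectors in $W\otimes K$.
The forms annihilated by these vectors are the forms on a quotient space of dimension $t+1$.
Those of degree $t$ make up a $K$-vector space of dimension $\binom{2t}{t}$.
If $\lambda>t$, all of them are annihilated by the powers $y^\lambda$.

Suppose that $\lambda\le t$.
The powers $y^\lambda$ span the subspace $I(Y)_\lambda^{\perp}\subset S^\lambda W$,
whose dimension is $H_Y(\lambda)\le2^\lambda$.
So they impose at most $2^\lambda\binom{2t-\lambda}{t}$ linear conditions. Since $\lambda\ge2$, we have
\[
  \binom{2t}{t}\Big/\binom{2t-\lambda}{t}=\prod_{i=0}^{\lambda-1}\frac{2t-i}{t-i}>2^\lambda .
\]
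In both cases there is a nonzero solution over $K$. Clearing denominators gives $P$.
\end{proof}

Fix such a $P$.
For $z=(z_1,\dots,z_p)\in W^p$, let $z^{(j)}\in W^{p-1}$ be obtained by omitting $z_j$. Define
\[
  \Sigma_z:=\bigl\{x\in W\ \big|\ P(z^{(j)};x)=0\ \text{ for } j=1,\dots,p\bigr\}.
\]
For general $z$ this set has dimension $t$, so the differences of its points do not fill $W$.
The next lemma bounds the degree of an equation that they satisfy.

\begin{lemma}\label{lem_differences}
There is a nonzero polynomial $\widetilde R(z;x)$ on $W^p\times W$, homogeneous of degree $D=mt^4$ in $x$, such that
$\widetilde R(z;x-x')=0$ for all $z\in W^p$ and all $x,x'\in\Sigma_z$.
\end{lemma}

\begin{proof}
Let $K$ now be the function field of $W^p$.
Complete $z_1,\dots,z_p$ to a basis of $W\otimes K$,
and let $\xi_1,\dots,\xi_p,\eta_1,\dots,\eta_t$ be the corresponding coordinates.
The form $P_j:=P(z^{(j)};\cdot)$ involves only $\xi_j$ and the $\eta_i$.
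The coefficient of $\xi_j^t$ in it is $P(z^{(j)};z_j)$, which is a nonzero element of $K$.
Hence the graded ring
\[
  K[x,x']\big/\bigl(P_j(x),\,P_j(x')\ \big|\ 1\le j\le p\bigr)
\]
is generated by $t^{2p}$ monomials as a module over the polynomial ring in the $2t$ variables $\eta_i,\eta_i'$.
Its part of degree $D$ has dimension at most $t^{2p}\binom{D+2t-1}{2t-1}$.
On the other hand, $m\ge3t$ gives
\[
  \binom{D+m-1}{m-1}\Big/\binom{D+2t-1}{2t-1}
  =\prod_{i=2t}^{m-1}\frac{D+i}{i}
  >\Bigl(\frac Dm\Bigr)^{m-2t}=t^{4(m-2t)}\ge t^{2p}.
\]
So some nonzero form of degree $D$ in the $m$ coordinates of $x-x'$
is a combination of the $P_j(x)$ and $P_j(x')$ with coefficients in $K[x,x']$.
After clearing all denominators in this identity, we may evaluate it at any $z\in W^p$.
\end{proof}

Choose $z^0\in W^p$ so that the form
\begin{equation}\label{equ_R}
  R:=\widetilde R(z^0;\cdot)
\end{equation}
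is nonzero. Its degree is $mt^4<m^5$. This is the form in Theorems~\ref{thm_product} and~\ref{thm_algebra}.

\section{Limits of translates}\label{sec_limits}

Let $\mathcal P\subset S^tW^*$ be the span of the forms $P(z_1,\dots,z_{p-1};\cdot)$ for all $z_i\in W$, and let
\[
  B:=\Sym W/\Ann(\mathcal P)=B_0\oplus\dots\oplus B_t
\]
be its apolar algebra. By Lemma~\ref{lem_cones},
\begin{equation}\label{equ_nilpotent_in_B}
  y^\lambda=0\ \text{ in } B\qquad\text{for all } y\in\hat Y .
\end{equation}
Consider the irreducible cone
\[
  \Gamma:=\overline{\{c\exp(x)\mid c\in\CC,\ x\in W\}}\subset B .
\]
The set under the bar is constructible, so its Zariski and Euclidean closures agree.
By Taylor's formula, $\exp(x)$ acts on $\mathcal P$ as translation by $x$.
Thus the points of $\Gamma$ describe the limits of rescaled translates of the forms in $\mathcal P$.

The following lemma says that if such a limit vanishes at the origin,
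then the translation vectors approach the small set $\Sigma_z$.
They are allowed to tend to infinity, and the conclusion is about their actual distance from $\Sigma_z$.

\begin{lemma}\label{lem_approach}
Suppose that $b=\lim_{\nu\to\infty}c_\nu\exp(x_\nu)$ is a nonzero element of $B$ with $b_t=0$.
Then for every $z$ in a dense Zariski open subset of $W^p$
there are points $\tilde x_\nu\in\Sigma_z$ with $\tilde x_\nu-x_\nu\to0$.
\end{lemma}

\begin{proof}
For $\zeta\in W^{p-1}$ put $Q(\zeta;\cdot):=b\hook P(\zeta;\cdot)$.
Then $Q$ is a polynomial on $W^{p-1}\times W$.
It is nonzero, because $b\ne0$ in $B$. We also have $Q(\zeta;0)=b_t\hook P(\zeta;\cdot)=0$.
By Taylor's formula, for each $\zeta$,
\[
  c_\nu P(\zeta;x_\nu+x)\longrightarrow Q(\zeta;x)
\]
as polynomials in $x$ of degree at most $t$.

The conditions $Q(z^{(j)};z_j)\ne0$ for $j=1,\dots,p$ define a dense open subset of $W^p$.
Take $z$ in this subset. The polynomials in one variable
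\[
  \tau\longmapsto c_\nu P(z^{(j)};x_\nu+\tau z_j)
\]
converge to $Q(z^{(j)};\tau z_j)$, which vanishes at $\tau=0$ but not at $\tau=1$.
By Hurwitz's theorem, for large $\nu$ they have roots $\tau_{j,\nu}$ with $\tau_{j,\nu}\to0$.
Also $c_\nu\ne0$ for large $\nu$. For these $\nu$ put
\[
  \tilde x_\nu:=x_\nu+\sum_{j=1}^p\tau_{j,\nu}z_j .
\]
The form $P(z^{(j)};\cdot)$ is invariant under translation by multiples of $z_i$ for $i\ne j$.
Hence $P(z^{(j)};\tilde x_\nu)=P(z^{(j)};x_\nu+\tau_{j,\nu}z_j)=0$ for each $j$,
which means that $\tilde x_\nu\in\Sigma_z$.
For the finitely many remaining $\nu$ take $\tilde x_\nu=0$.
\end{proof}

\begin{prop}\label{prop_no_common_zero}
Let $G\in W$ satisfy $R(G)\ne0$. If $b\in\Gamma$ and
\[
  b_t=0,\qquad\bigl(\exp(-G)\,b\bigr)_t=0,
\]
then $b=0$.
\end{prop}

\begin{proof}
Suppose that $b\ne0$, and write $b=\lim c_\nu\exp(x_\nu)$.
Then $\exp(-G)b=\lim c_\nu\exp(x_\nu-G)$ is nonzero too, and Lemma~\ref{lem_approach} applies to both sequences.
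For general $z$ it gives points $\tilde x_\nu,\tilde x'_\nu\in\Sigma_z$ with
$\tilde x_\nu-x_\nu\to0$ and $\tilde x'_\nu-(x_\nu-G)\to0$.
Thus $\tilde x_\nu-\tilde x'_\nu\to G$, and Lemma~\ref{lem_differences} yields $\widetilde R(z;G)=0$.
This holds for general $z$, hence for all $z$, and in particular for $z^0$.
By \eqref{equ_R} we get $R(G)=0$, a contradiction.
\end{proof}

\section{Tensor powers of the apolar algebra}\label{sec_powers}

Proposition~\ref{prop_no_common_zero} says that $B_{<t}\cap\exp(G)B_{<t}$ contains no nonzero point of $\Gamma$.
We need an algebra in which the corresponding intersection is zero.
We obtain it as the linear span of a high degree Veronese reembedding of $\Gamma$.

Let $T=\bigoplus_jT_j$ be the homogeneous coordinate ring of $\Gamma$. It is a domain generated by $T_1$.
The next lemma is a case of Vasconcelos' bound on reduction numbers \cite{Vas96}. We include its short proof.

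\begin{lemma}\label{lem_reduction}
Let $L\subset T_1$ be a space of linear forms with no common zero on $\Gamma\setminus\{0\}$.
Then $T_j=L\,T_{j-1}$ for all $j\ge t^m$.
\end{lemma}

\begin{proof}
Let $m'=\dim B_1\le m$.
The map $x\mapsto[\exp(x)]$ is injective on $B_1$ and has dense image in $\PP\Gamma$, so $\dim\PP\Gamma=m'$.
Composition with $\exp$ embeds $T_j$ in the space of polynomials of degree at most $jt$ on $B_1$.
Thus $\dim T_j\le\binom{jt+m'}{m'}$ for all $j$, and the degree $\Delta$ of $\PP\Gamma$ is at most $t^{m'}\le t^m$.

A general subspace $L'\subset L$ of dimension $m'+1$ gives a Noether normalisation $S=\Sym L'\subset T$,
and the extension of fraction fields has degree $\Delta$.
Let $\theta\in T_1$. Its minimal polynomial over the fraction field of $S$ has some degree $\delta\le\Delta$,
and the coefficients lie in $S$ because $S$ is normal.
The homogeneous part of degree $\delta$ of this equation shows that $\theta^\delta\in L'T$.
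Hence $\theta^\Delta\in LT$.
The powers $\theta^\Delta$ span $T_\Delta$, so $T_\Delta=L\,T_{\Delta-1}$. The claim follows on multiplying by $T_{j-\Delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_algebra}]
Put
\[
  q=\lambda t^m,\qquad e=2q+t^m,\qquad \alpha=2q\lambda,\qquad k=qt .
\]
Then $k/\alpha=t/(2\lambda)$. Let $A$ be the image of the homomorphism of graded algebras
\[
  \Sym W\longrightarrow B^{\otimes e},\qquad
  w\longmapsto\sum_{i=1}^e1\otimes\dots\otimes w\otimes\dots\otimes1\quad(w\in W),
\]
where $w$ stands in the $i$-th place and $B^{\otimes e}$ is graded by total degree.
By \eqref{equ_nilpotent_in_B}, we have $y^{e(\lambda-1)+1}=0$ in $A$ for $y\in\hat Y$.
Since $e(\lambda-1)=2q\lambda-2q+t^m(\lambda-1)\le\alpha$, this proves~\ref{item_nilpotent}.

The elements $\exp(x)$ with $x\in W$ span $A$.
Indeed, rescaling $x$ shows that their span contains every power $x^j$, and these powers span $A_j$.
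Inside $B^{\otimes e}$, the element $\exp(x)\in A$ is the $e$-th tensor power of $\exp(x)\in B$.
Thus $A$ is the span of the tensors $b^{\otimes e}$ with $b\in\Gamma$. It follows that
\[
  \langle\theta_1\cdots\theta_e,\,a\rangle:=(\theta_1\otimes\dots\otimes\theta_e)(a),
  \qquad\theta_i\in B^*,\ a\in A,
\]
is a well defined perfect pairing between $T_e$ and $A$.

Now suppose that $R(G)\ne0$.
Let $L_1\subset B^*=T_1$ consist of the functionals that depend only on the component $b_t$,
and let $L_2$ consist of the functionals $b\mapsto\theta(\exp(-G)b)$ with $\theta\in L_1$.
By Proposition~\ref{prop_no_common_zero}, the space $L_1+L_2$ has no common zero on $\Gamma\setminus\{0\}$.
Lemma~\ref{lem_reduction} gives
\begin{equation}\label{equ_two_halves}
  T_e=(L_1+L_2)^{2q}\,T_{t^m}=L_1^q\,T_{e-q}+L_2^q\,T_{e-q}.
\end{equation}

Take $a\in A_{<k}\cap\exp(G)A_{<k}$.
All the components of $a$ have total degree less than $qt$,
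so its projection to $B_t^{\otimes q}\otimes B^{\otimes(e-q)}$ is zero.
Thus $a$ pairs to zero with $L_1^qT_{e-q}$.
The same holds for $\exp(-G)a$, which also lies in $A_{<k}$.
Multiplication by $\exp(-G)\in A$ acts on each tensor factor as multiplication by the unit $\exp(-G)\in B$.
Hence $a$ pairs to zero with $L_2^qT_{e-q}$.
By \eqref{equ_two_halves} we conclude that $a=0$, which proves~\ref{item_separating}.
\end{proof}

\begin{rem}\label{rem_size}
The algebra $A$ vanishes in degrees above $et$, so $\dim A\le(et+1)^m\le(3\lambda t^{m+1})^m$.
If $Y$ is defined over $\QQ$, then so is the linear system solved in Lemma~\ref{lem_cones}.
In that case we choose $P$ with rational coefficients, and then $B$ and $A$ are defined over $\QQ$.
\end{rem}

\section{Border rank versus cactus rank}\label{sec_proofs}

From now on $A$, $\alpha$, $k$ and $R$ are those of Theorem~\ref{thm_algebra},
and $M_r(F)$ is the associated matrix \eqref{equ_matrix}.
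Since $m\ge3$, we have $t\ge m/5$, and so $k/\alpha\ge m/(10\lambda)$.
Proposition~\ref{prop_injective} therefore takes the following form.

\begin{cor}\label{cor_criterion}
Suppose that $F\in W\otimes S^dU$ is divisible by $(uv)^{h-1}$, where $h\ge1$,
and that the polynomial $R(\Phi_F(s))$ is not identically zero.
Then $M_r(F)$ is injective for $r<mh/(10\lambda)$, and $\br(F)\ge mh/(10\lambda)$.\qed
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm_explicit}]
We have $d/2\le a_i\le d/2+d/m^5\le3d/5$.
So $F$ is divisible by $(uv)^{h-1}$ for $h=\lceil2d/5\rceil$. Further,
\[
  \Phi_F(s)=s^{\lfloor d/2\rfloor+1}\sum_{i=0}^{m-1}\binom{d}{a_i}^{-1}w_i\,s^{m^{5i}}.
\]
Write $R$ in the coordinates dual to the $w_i$.
A monomial of $R$ with exponents $\beta_0,\dots,\beta_{m-1}$ contributes to $R(\Phi_F(s))$
a nonzero multiple of the power of $s$ with exponent
\[
  (\lfloor d/2\rfloor+1)\deg R+\sum_i\beta_im^{5i}.
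\]
All the $\beta_i$ are less than $m^5$, so distinct monomials give distinct exponents.
Hence $R(\Phi_F(s))\ne0$.
By Corollary~\ref{cor_criterion}, the map $M_r(F)$ is injective for $r<md/(25\lambda)$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_equations}]
Part~\ref{item_vanish} is Proposition~\ref{prop_secant_in_locus}.
Part~\ref{item_size} follows from the description of the matrix after \eqref{equ_matrix} and from Remark~\ref{rem_size}.
The second statement of~\ref{item_nontrivial} was shown in the preceding proof.
For the first, take $G$ with $R(G)\ne0$ and put
\begin{equation}\label{equ_balanced}
  F=G\otimes u^{\lceil d/2\rceil}v^{\lfloor d/2\rfloor}.
\end{equation}
Corollary~\ref{cor_criterion} applies with $h=\lfloor d/2\rfloor+1\ge(d+1)/2$.
So $M_r(F)$ is injective for $r<m(d+1)/(20\lambda)$, and injectivity is an open condition on $F$.
\end{proof}

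\begin{proof}[Proof of Theorem~\ref{thm_product}]
Let $f\in S^dU$ have border rank $\rho$.
By Sylvester's theorem \cite[\S1.3]{IK99}, $\rho$ is the lowest degree of a nonzero operator annihilating $f$.
So the catalecticant map $S^{\rho-1}U^*\to S^{d-\rho+1}U$ is injective, and its transpose is surjective.
Hence some $\Theta\in S^{d-\rho+1}U^*$ sends $f$ to the monomial
$g=u^{\lceil(\rho-1)/2\rceil}v^{\lfloor(\rho-1)/2\rfloor}$.
The linear map $\mathrm{id}_W\otimes\Theta$ sends each $y\otimes\ell^d$ to a multiple of $y\otimes\ell^{\rho-1}$,
so it does not increase border rank.
Applying Corollary~\ref{cor_criterion} to $G\otimes g$ with $h=\lfloor(\rho-1)/2\rfloor+1\ge\rho/2$, we obtain
\[
  \br(G\otimes f)\ge\br(G\otimes g)\ge\frac{m\rho}{20\lambda}.\qedhere
\]
\end{proof}

To compare these bounds with the barrier we need two elementary estimates.

\begin{lemma}\label{lem_lambda}
Let $Y$ be the Veronese embedding of $\PP^n$ of degree $\delta$,
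and let $c$ be a positive integer with $2.72\,(\delta c+1)\le2^c$. Then $\lambda(Y)\le cn$.
In particular $\lambda(Y)\le6n$ for $\delta=3$.
For the Segre variety $\PP^n\times\PP^n\times\PP^n$ we have $\lambda\le17n$.
\end{lemma}

\begin{proof}
We use the inequality $\binom{an}{n}\le(2.72\,a)^n$.
For the Veronese variety it gives $H_Y(cn)=\binom{(\delta c+1)n}{n}\le2^{cn}$, and $2.72\cdot19<2^6$.
For the Segre variety it gives $H_Y(17n)=\binom{18n}{n}^3\le49^{3n}<2^{17n}$.
\end{proof}

\begin{lemma}\label{lem_upper}
If every point of $\PP W$ has cactus rank at most $g$ with respect to $Y$,
then every point of $\PP(W\otimes S^dU)$ has cactus rank at most $g(d+1)$ with respect to $X_d$.
The same holds for border rank.
\end{lemma}

\begin{proof}
Choose distinct points $[\ell_0],\dots,[\ell_d]$ of $\PP U$.
The powers $\ell_i^d$ form a basis of $S^dU$, so any $F$ equals $\sum_iG_i\otimes\ell_i^d$ for some $G_i\in W$.
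If $G_i$ lies in the span of a finite scheme $Z_i\subset Y$,
then $F$ lies in the span of the disjoint union of the schemes $Z_i\times\{[\ell_i]\}$.
The statement about border rank follows from the same expression by subadditivity.
\end{proof}

Bernardi and Ranestad \cite[Thm~3]{BR13} proved that every form of degree $2b+1$ in $n+1$ variables
has cactus rank at most $2\binom{n+b}{b}$. We use this in both remaining proofs.

\begin{proof}[Proof of Theorem~\ref{thm_cubics}]
Let $Y$ be the cubic Veronese embedding of $\PP^n$.
Then $m\ge n^3/6$ and $\lambda\le6n$, so Theorem~\ref{thm_explicit} gives $\br(F)\ge n^2d/900$.
Every cubic has cactus rank at most $2n+2$.
By the Alexander--Hirschowitz theorem \cite{AH95}, its border rank is at most $\lceil m/(n+1)\rceil+1\le\binom{n+2}{2}$.
Lemma~\ref{lem_upper} now gives both upper bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_gap}]
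Fix $b\ge1$ with $b/(2b+1)>1/2-\varepsilon$, and let $Y$ be the Veronese embedding of $\PP^n$ of degree $2b+1$.
Take $d=m^{5m}$, $X=X_d$ and $N=m(d+1)$, and apply Theorem~\ref{thm_explicit} with the monomial basis.
As $n\to\infty$, the number $m$ has order $n^{2b+1}$ and $\lambda=O(n)$.
So the border rank of the resulting form is at least a positive constant times $n^{2b}d$.
All cactus ranks are $O(n^bd)$ by Lemma~\ref{lem_upper}.
The ratio is at least a positive constant times $n^b$, while $\log N=O(n^{2b+1}\log n)$.
The claim follows for large $n$.
\end{proof}

\begin{example}
Let $Y=\PP^n\times\PP^n\times\PP^n$.
Theorem~\ref{thm_explicit} gives explicit elements of $(\CC^{n+1})^{\otimes3}\otimes S^d\CC^2$
of border rank at least $n^2d/425$. No element has border rank above $(n+1)^2(d+1)$.
The cactus variety $\cactus{6n+2}{Y}$ fills its ambient space \cite[\S1.3]{Buc26}.
Applying the proof of Lemma~\ref{lem_upper} to a general $F$, we see that the barrier is at most $(6n+2)(d+1)$.
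\end{example}

\section{Improving the bounds}\label{sec_improving}

\subsection{Bounds on the degree $d$ and the invariant $\lambda$}

The form in Theorem~\ref{thm_explicit} does not depend on $Y$.
For a statement with this uniformity, the degree $d$ has to be exponential in $m$.

\begin{example}
Take any $d\ge1$ and any nonzero $F$, and write $F=\sum_{i=0}^dG_i\otimes\ell_i^d$ as in Lemma~\ref{lem_upper}.
Lagrange interpolation gives a polynomial map $\CC\to W$ of degree at most $d+m$
whose image contains all the $G_i$ and a basis of $W$.
Let $Y\subset\PP W$ be the resulting curve. Then $\br(F)\le d+1$.
Since $H_Y(j)\le(d+m)j+1$, we have $\lambda=O(\log(d+m))$.
The inequality $\br(F)\ge md/(25\lambda)$ would force $\lambda\ge m/50$,
so it can hold only if $\log(d+m)$ is at least a constant times $m$.
\end{example}

The example also shows that $\lambda$ cannot be replaced in Theorem~\ref{thm_explicit} by a constant multiple of $\dim Y$.
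It does not exclude a smaller degree for a particular $Y$, such as the one in Theorem~\ref{thm_cubics}.
No lower bound on $d$ is needed in Theorem~\ref{thm_product},
or for the nontriviality of the equations in Theorem~\ref{thm_equations}.
We have not tried to optimise the numerical constants.

\subsection{Equivariant equations}

Our algebra $A$ depends on the choice of $P$, but there is a canonical substitute.
Keep $\alpha$ and $k$. Consider the proper homogeneous ideals of $\Sym W$ that contain $y^{\alpha+1}$ for all $y\in\hat Y$,
and for which a general $G$ is $k$-separating in the quotient.
This family is nonempty by Theorem~\ref{thm_algebra}, and it is closed under finite intersections.
Its members have bounded codimension, because $\hat Y$ spans $W$.
So it has a smallest member, which is invariant under all linear automorphisms of $\hat Y$.
The $k$-separating property is preserved when $G$ is rescaled.
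Hence Propositions~\ref{prop_secant_in_locus} and~\ref{prop_injective},
the latter applied to \eqref{equ_balanced} with general $G$,
show that the corresponding matrix also gives nontrivial equations for $r<m(d+1)/(20\lambda)$.

\subsection{Other formats}

The factor $\PP^1$ enters through \eqref{equ_simple_pole}: each point of $X_d$ contributes one simple pole to a function of one variable.
With $\PP^2$ in place of $\PP^1$ one would hope for a factor $d^2$ in the lower bound, and our argument does not give it.
Nor does it give an unbounded gain over the barrier for ordinary Veronese varieties or for $n\times n\times n$ tensors.
As far as we know, these cases remain open.

\end{document}
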